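# Cap set bounds for symmetric groups from irreversibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cap set theorem and its relatives bound the size of multiplicative matchings in powers of a fixed finite group. The symmetric groups are not of this form, and no comparable bound was known for them. It has also been open, since the work of Cohn and Umans, whether they can prove that the matrix multiplication exponent $\omega$ equals 2.

We prove that a multiplicative matching in $S_n$ has at most $n!\,e^{-c\sqrt n}$ elements, for an absolute constant $c>0$, and that this bound tensorizes. Two consequences follow. Every subset of $S_n$ of density $e^{-c'\sqrt n}$ contains distinct elements with $xz=y^2$, for large $n$. Moreover, there is an absolute $\varepsilon>0$ such that no simultaneous triple product construction in a symmetric or alternating group, or in a power of one, proves $\omega<2+\varepsilon$. The proof applies the irreversibility method of Christandl, Vrana and Zuiddam over a field whose characteristic grows with $n$.

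## 1. Introduction

### 1.1.

A *multiplicative matching* of size $M$ in a finite group $G$ is a list of triples $(a_i,b_i,c_i)$, $1\le i\le M$, such that
$$a_ib_jc_k=1\iff i=j=k .$$
Upper bounds on such matchings control progression-free sets, and they limit the matrix multiplication algorithms that $G$ can support. We give such a bound for the symmetric groups. It is strong enough to settle whether these groups can prove $\omega=2$.

### 1.2. Matchings in groups

The polynomial method of Croot, Lev and Pach [CLP17] and Ellenberg and Gijswijt [EG17] was extended to matchings in abelian groups of bounded exponent by Blasiak et al. [BCC+17]. Petrov [Pet16] and Blasiak, Church, Cohn, Grochow and Umans [BCCGU17] replaced polynomials by ideals in modular group algebras. Sawin [Saw18] obtained an exponential saving for the powers of every fixed nontrivial group.

Symmetric groups were among the first candidates in the approach of Cohn and Umans to fast matrix multiplication [CU03]. In [BCCGU17], constructions from three Young subgroups were ruled out, and the case of arbitrary subsets of $S_n$ was left open. Blasiak, Cohn, Grochow, Pratt and Umans [BCGPU23] ruled out triple product constructions in groups of Lie type. This left the alternating groups as the last infinite family of nonabelian simple groups.

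Their argument uses quasirandomness [Gow08], which saves only a power of $n$ in $A_n$. A barrier needs a saving comparable to the number of conjugacy classes, which is $e^{\Theta(\sqrt n)}$.

### 1.3. Our bound: informal explanation

Christandl, Vrana and Zuiddam [CVZ21] compare the cost of building a tensor from independent scalar products with the number of such products that can be recovered from it. They call the mismatch *irreversibility*, and they bound the return trip with Strassen's support functionals. A matching is a return trip
$$\text{multiplication in the group algebra}\longrightarrow\text{independent scalar products}$$
that only sets variables to zero. It works over every field, so we may choose a field over which the return trip is lossy.

In $\mathbb F_2[(\mathbb Z/2)^w]$ the loss comes from a grading. Degrees add under multiplication, but nearly all of the algebra lies near the middle degree.

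The algebra $\mathbb F_p[S_n]$ also has a grading, found by Brundan and Kleshchev. We first remove the part of this grading that lives inside the simple modules. The remaining degrees are governed by graded decomposition numbers, which are unknown in general.

We therefore take $p$ slightly below $4\sqrt n$. The Young diagram of a typical representation meets about $4\sqrt n$ diagonals, so each residue modulo $p$ occurs on at most two of them. This lets us compute the decomposition numbers that we need. The diagram still has $\Omega(\sqrt n)$ hooks of length $p$, and these play the role of the $w$ coordinates of $(\mathbb Z/2)^w$.

### 1.4. Explicit statements

Let $M(G)$ be the largest size of a multiplicative matching in $G$.

**Theorem 1.** *There is a constant $c>0$ such that, for $G=S_n$ with $n\ge2$ or $G=A_n$ with $n\ge3$, and for all $m\ge1$,*
$$M(G^m)\le\bigl(|G|\,e^{-c\sqrt n}\bigr)^m .$$

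**Theorem 2.** *There is a constant $c'>0$ such that, for large $n$, every subset of $S_n$ with more than $n!\,e^{-c'\sqrt n}$ elements contains pairwise distinct $x,y,z$ with $xz=y^2$.*

The simultaneous triple product property (STPP) is recalled in Section 3.

**Theorem 3.** *There is a constant $\varepsilon>0$ with the following property. Let $G$ be a group as in Theorem 1, or a direct power of one, with character degrees $d_j$. Then every STPP construction $(A_i,B_i,C_i)_i$ in $G$ satisfies*
$$\sum_i\bigl(|A_i||B_i||C_i|\bigr)^{\beta/3}\le\sum_j d_j^{\,\beta}\qquad\text{for all }\beta\in[2,2+\varepsilon].$$
*Hence no such construction proves $\omega<2+\varepsilon$.*

### 1.5. Comparison and other applications

The barrier in [CVZ21] concerns powers of one group. That paper notes that growing families such as $S_n$ lie outside its results, and it does not study matchings or progressions in them. Theorem 3 is uniform in $n$. Compared with [BCCGU17], it allows arbitrary subsets and any number of simultaneous products, although their conclusion for Young subgroups is numerically stronger.

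Keevash and Lifshitz [KL23] derived an analogue of Roth's theorem in $S_n$ from global hypercontractivity. To our knowledge, no earlier bound for matchings or for the equation $xz=y^2$ in $S_n$ reaches density $e^{-c\sqrt n}$.

Several ingredients are borrowed. Filtrations of an algebra were used to bound slice rank in [BCCGU17, Saw18, BL20]. The comparison with the number of conjugacy classes appears in [BCGPU23]. The cup diagram calculus is that of Khovanov's arc algebra [Kho02], as developed by Brundan and Stroppel [BS11]. Related formulas for decomposition numbers appear in [LM04, CMT17]. Our contribution is to show that this calculus describes almost all of $\mathbb F_p[S_n]$ for a suitable $p$, and to deduce irreversibility.

Section 2 defines irreversibility for groups, and Section 3 derives a barrier from it. Section 4 develops the tools for bounding it. Section 5 applies them to $S_n$.

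## 2. Irreversibility of groups

### 2.1. Tensors and matchings

A tensor is a trilinear form over a field $\mathbb F$, written in chosen bases. We write $t\ge s$ if $s$ arises from $t$ by linear substitutions in the three arguments. We write $t\ge_{\mathrm M}s$ if the substitutions only delete, permute and rescale basis vectors. The diagonal tensor of size $r$ is $\langle r\rangle$, and $\langle a,b,c\rangle$ is the matrix multiplication tensor.

The *subrank* $Q(t)$ is the largest $r$ with $t\ge\langle r\rangle$. The *asymptotic subrank* is
$$\widetilde Q(t)=\lim_m Q(t^{\otimes m})^{1/m}=\sup_m Q(t^{\otimes m})^{1/m}.$$
Using $\ge_{\mathrm M}$ instead gives $Q_{\mathrm M}$ and $\widetilde Q_{\mathrm M}$. These two depend only on the support of $t$. They are supermultiplicative, and $\widetilde Q_{\mathrm M}\le\widetilde Q$ over every field.

**Proposition 4** ([Str88]; see [CVZ21] for the monomial form). $\widetilde Q_{\mathrm M}(\langle h,h,h\rangle)=h^2$.

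For a finite group $G$, let $t_G(x,y,z)$ be the coefficient of the identity in the product $xyz\in\mathbb F[G]$. This tensor is cyclically symmetric, and $t_G^{\otimes m}=t_{G^m}$. By definition $Q_{\mathrm M}(t_G)=M(G)$. We put
$$\widetilde M(G)=\widetilde Q_{\mathrm M}(t_G)=\sup_m M(G^m)^{1/m}.$$

### 2.2. Relative irreversibility

Let $k(G)$ be the number of conjugacy classes of $G$. The irreversibility of [CVZ21] measures the loss $|G|/\widetilde M(G)$ on the scale of $|G|$. For growing families we need the finer scale $k(G)$.

**Definition 5.**  The *relative irreversibility* of a nontrivial finite group is
$$\iota(G)=1+\frac{\log\bigl(|G|/\widetilde M(G)\bigr)}{\log k(G)} .$$

Passing to $G^m$ raises $|G|$, $\widetilde M(G)$ and $k(G)$ to the power $m$. Thus $\iota(G^m)=\iota(G)$.

**Proposition 6** ([Saw18]). *Every nontrivial finite group satisfies $\widetilde M(G)<|G|$.*

## 3. Irreversibility implies barriers

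Triples $(A_i,B_i,C_i)$, $1\le i\le r$, of nonempty subsets of $G$ form an *STPP construction* if the following holds. For $a\in A_i$, $b\in B_i$, $b'\in B_j$, $c\in C_j$, $c'\in C_k$ and $a'\in A_k$, the equation
$$(a^{-1}b)(b'^{-1}c)(c'^{-1}a')=1$$
forces $i=j=k$, $a=a'$, $b=b'$ and $c=c'$. Keeping only these quotients in the three arguments of $t_G$ shows that
$$t_G\ge_{\mathrm M}\bigoplus_i\langle|A_i|,|B_i|,|C_i|\rangle .\tag{1}$$

Put $v_i=|A_i||B_i||C_i|$. Cohn, Kleinberg, Szegedy and Umans [CKSU05] proved that $\sum_i v_i^{\omega/3}\le\sum_j d_j^{\,\omega}$. A construction bounds $\omega$ by excluding the exponents at which this inequality fails.

**Lemma 7.** *Every STPP construction satisfies $\sum_i v_i^{2/3}\le\widetilde M(G)$.*

*Proof.* Let $\sigma=\sum_i v_i^{2/3}$. Expand the $N$-th power of (1), and group the summands according to how often each index $i$ occurs. There are at most $(N+1)^r$ groups. So one of them consists of $L$ copies of a tensor $\langle a,b,c\rangle$ with
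$$L\,(abc)^{2/3}\ge\sigma^N/(N+1)^r .$$
By cyclic symmetry, $t_G^{\otimes N}$ also restricts monomially to the two cyclic shifts of $\langle L\rangle\otimes\langle a,b,c\rangle$. Multiplying the three restrictions gives
$$t_G^{\otimes3N}\ge_{\mathrm M}\langle L^3\rangle\otimes\langle abc,abc,abc\rangle .$$
By Proposition 4, $\widetilde M(G)^{3N}\ge L^3(abc)^2$. Now let $N\to\infty$. ∎

**Theorem 8.** *Every STPP construction in a nontrivial finite group $G$ satisfies*
$$\sum_i v_i^{\beta/3}\le\sum_j d_j^{\,\beta}\qquad\text{for }2\le\beta\le2\iota(G).$$

*Proof.* Write $k=k(G)$ and $\iota=\iota(G)$. Since $\beta/2\ge1$, Lemma 7 gives
$$\sum_i v_i^{\beta/3}\le\widetilde M(G)^{\beta/2}=|G|^{\beta/2}k^{-(\iota-1)\beta/2}\le|G|^{\beta/2}k^{1-\iota}.$$
There are $k$ character degrees, and their squares sum to $|G|$. Convexity gives $\sum_j d_j^{\,\beta}\ge|G|^{\beta/2}k^{1-\beta/2}$. The claim follows from $\beta/2\le\iota$. ∎

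## 4. Methods for lower bounding irreversibility

### 4.1. The support functional

We use the following case of Strassen's support functional bound [Str91], valid over every field and in any bases:
$$\log_2\widetilde Q(t)\le\max_P\tfrac13\bigl(H(P_1)+H(P_2)+H(P_3)\bigr).\tag{2}$$
Here $P$ ranges over probability distributions on the support of $t$, the $P_i$ are its marginals, and $H$ is Shannon entropy.

**Lemma 9.** *Let $t$ have format $D\times D\times D$, and let $0<\delta\le1$. Suppose that $t$ vanishes on $X_1\times X_2\times X_3$, where each $X_i$ is a subspace of codimension at most $\delta D$. Then $\widetilde Q(t)\le2\delta^{1/3}D$.*

*Proof.* Extend a basis of each $X_i$ by at most $\delta D$ extra vectors. Every triple in the support uses an extra vector. So if $s_i$ is the mass that $P_i$ puts on extra vectors, then $s_1+s_2+s_3\ge1$. Also
$$H(P_i)\le1+\log_2D+s_i\log_2\delta .$$
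Average over $i$ and apply (2). ∎

### 4.2. Binomial gradings

For a $\mathbb Z$-graded space $V$, write $\dim_qV=\sum_j(\dim V_j)q^j$.

**Proposition 10.** *Let $R=\mathbb F[G]$ be $\mathbb Z$-graded as an algebra. Let $(e_\alpha)$ be orthogonal idempotents of degree zero with sum $e$, and let $w_\alpha\ge w_0>0$ be integers. Assume the following.*

1. *$\dim eRe\ge(1-\eta)|G|$.*
2. *If $e_\alpha Re_{\alpha'}\ne0$, then $w_\alpha=w_{\alpha'}=:w$ and $\dim_qe_\alpha Re_{\alpha'}=q^w(q+q^{-1})^\ell$ for some $0\le\ell\le w$.*

*Then, over $\mathbb F$,*
$$\widetilde M(G)\le\widetilde Q(t_G)\le2\bigl(\eta+\exp(-w_0/18)\bigr)^{1/3}|G| .$$

*Proof.* Define
$$X=\bigoplus_{\alpha,\alpha'}(e_\alpha Re_{\alpha'})_{\ge2w_\alpha/3},\qquad Y=\bigoplus_{\alpha,\alpha'}(e_\alpha Re_{\alpha'})_{\ge4w_\alpha/3}.$$
Two summands of $X$ with nonzero product have the same $w$. Hence $XX\subseteq Y$.

In a nonzero $e_\alpha Re_{\alpha'}$, the degree of a uniformly random homogeneous basis vector is $w$ plus a sum of at most $w$ independent signs. By Hoeffding's inequality, a deviation of at least $w/3$ in a given direction has probability at most $\exp(-w/18)$. Therefore
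$$\operatorname{codim}X\le\bigl(\eta+\exp(-w_0/18)\bigr)|G|,\qquad\dim Y\le\exp(-w_0/18)\,|G| .$$

Let $Z$ consist of all $z$ such that $yz$ has identity coefficient zero for every $y\in Y$. Then $\operatorname{codim}Z\le\dim Y$, and $t_G$ vanishes on $X\times X\times Z$. Apply Lemma 9 with $\delta=\eta+\exp(-w_0/18)$. If $\delta>1$, the claim is trivial. ∎

**Example 11.** The algebra $\mathbb F_2[(\mathbb Z/2)^w]$ equals $\mathbb F_2[x_1,\dots,x_w]/(x_1^2,\dots,x_w^2)$. With $\deg x_i=2$, it satisfies the hypotheses with the single idempotent $1$. This is the usual polynomial method.

### 4.3. Cup diagrams

The following calculus produces the polynomials in condition 2. It is standard [Kho02, BS11], and we prove the two facts that we need.

Consider words with positions $0,\dots,p-1$ and letters $\circ,\times,\wedge,\vee$. Take their linear combinations over $\mathbb Z[q,q^{-1}]$, with the bilinear form $(\cdot,\cdot)$ for which the words are orthonormal.

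A *cup diagram* $C$ marks each position as $\circ$, as $\times$, or as *free*, and joins some disjoint pairs of free positions by *arcs*. The other free positions are *rays*. Arcs may not cross, and no ray may lie between the ends of an arc.

An *orientation* of $C$ is a word that keeps the letters $\circ$ and $\times$, has $\wedge$ on every ray, and has $(\vee,\wedge)$ or $(\wedge,\vee)$ on the left and right ends of every arc. Its *degree* is the number of arcs carrying $(\wedge,\vee)$. Put
$$y_C=\sum_{\text{orientations }\lambda}q^{\deg\lambda}\,\lambda .$$
Exactly one orientation has degree zero. In every orientation, the number of letters $\vee$ equals the number of arcs.

Two free positions $a<b$ are *neighbours* if no free position lies between them. The *contraction* $\kappa_{ab}$ acts on the letters at $(a,b)$ by
$$(\vee,\wedge)\mapsto q^{-1}(\circ,\times),\qquad(\wedge,\vee)\mapsto(\circ,\times),\qquad(\wedge,\wedge),(\vee,\vee)\mapsto0 .\tag{3}$$

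**Lemma 12.** *If $a<b$ are neighbours in $C$, then $\kappa_{ab}\,y_C$ is $0$, $y_{C'}$ or $(q+q^{-1})y_{C'}$, where $C'$ is a cup diagram with one arc fewer.*

*Proof.* If both positions are rays, the result is zero. If they are joined to each other, their arc disappears with a factor $q^{-1}+q$.

Otherwise, by the two conditions on cup diagrams, either $b$ is joined to some $c>b$, or $a$ is joined to some $c<a$. In the first case, the arc contributes $(\vee,\wedge)+q(\wedge,\vee)$ at $(b,c)$.

- A letter $\wedge$ at $a$ selects the first term. It leaves $\wedge$ at $c$ with coefficient $1$.
- A letter $\vee$ at $a$ selects the second term. It leaves $\vee$ at $c$ with coefficient $q\cdot q^{-1}=1$.

So the arc disappears and the letter at $a$ moves to $c$. The ray or arc that ended at $a$ now ends at $c$. The positions between $b$ and $c$ are matched among themselves or are not free. Hence the result is a cup diagram, and a moved arc keeps the order of its two ends.

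In the second case, the same calculation moves the letter at $b$ to $c$ with coefficient $1$. ∎

**Lemma 13.** *If $(y_C,y_{C'})\ne0$, then $C$ and $C'$ have the same number $w$ of arcs, and*
$$(y_C,y_{C'})=q^w(q+q^{-1})^\ell\quad\text{for some }0\le\ell\le w .$$

*Proof.* The diagrams share an orientation. So they have the same free positions and the same number $w$ of arcs. For $w=0$ the pairing is $1$.

For $w>0$, choose an innermost arc $(a,b)$ of $C$. Its ends are neighbours. Let $C_0$ be $C$ with this arc replaced by $(\circ,\times)$. By (3),
$$(y_C,y_{C'})=q\,(y_{C_0},\kappa_{ab}\,y_{C'}).$$
Now use Lemma 12 and induction on $w$. ∎

## 5. Irreversibility of the symmetric groups

### 5.1. The graded group algebra

Let $p$ be an odd prime and $R=\mathbb F_p[S_n]$. The node in row $a$ and column $b$ of a Young diagram has *content* $b-a$. Its *residue* is its content modulo $p$.

For a residue $i$, define an operator on linear combinations of partitions by
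$$F_i\lambda=\sum_A q^{N_A}\,(\lambda\cup A).$$
The sum is over the addable nodes $A$ of residue $i$. The exponent $N_A$ is the number of addable nodes minus the number of removable nodes of $\lambda\cup A$ that have residue $i$ and lie in rows below $A$.

For a residue sequence $\mathbf i=(i_1,\dots,i_n)$, put
$$x_{\mathbf i}=F_{i_n}\cdots F_{i_1}\varnothing .$$
A partition occurs in $x_{\mathbf i}$ exactly when it has a standard tableau with residue sequence $\mathbf i$.

We use the following results of Brundan and Kleshchev, of Brundan, Kleshchev and Wang, and of Hu and Mathas. A partition is *$p$-restricted* if consecutive parts, including trailing zeros, differ by less than $p$.

**Theorem 14** ([BK09a, BK09b, BKW11, HM10]). *The algebra $R$ has a $\mathbb Z$-grading and orthogonal degree-zero idempotents $e(\mathbf i)$, summing to $1$, with the following properties.*

1. *The simple modules $D^\mu$ are indexed by the $p$-restricted partitions of $n$ and are absolutely simple. They are graded so that $m_\mu(\mathbf i):=\dim_qe(\mathbf i)D^\mu$ is invariant under $q\mapsto q^{-1}$.*
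2. *The Specht modules $S^\lambda$ are graded so that $\dim_qe(\mathbf i)S^\lambda$ is the coefficient of $\lambda$ in $x_{\mathbf i}$. The graded multiplicities $d_{\lambda\mu}(q)$ of $D^\mu$ in $S^\lambda$ satisfy $d_{\mu\mu}=1$, and they vanish unless $\lambda$ dominates $\mu$.*
3. *The graded projective covers $P^\mu$ of the $D^\mu$ satisfy*
$$\dim_q\operatorname{Hom}_R(P^\mu,P^\nu)=\sum_\lambda d_{\lambda\mu}(q)\,d_{\lambda\nu}(q).$$

Write $g_\mu=\sum_\lambda d_{\lambda\mu}(q)\,\lambda$. Applying $e(\mathbf i)$ to graded composition series of the Specht modules gives
$$x_{\mathbf i}=\sum_\mu m_\mu(\mathbf i)\,g_\mu .\tag{4}$$

We now change the grading. As an ungraded module, $R\cong\bigoplus_\mu(P^\mu)^{\oplus\dim D^\mu}$. Grade the right side without shifting any summand. Through $R\cong\operatorname{End}_R(R)^{\mathrm{op}}$, this defines a second algebra grading on $R$, which we call the *reduced grading*.

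The projections onto the summands are orthogonal idempotents $e_\alpha$ of reduced degree zero. Say that $\alpha$ has *type* $\mu$ if its summand is $P^\mu$. If $\alpha,\alpha'$ have types $\mu,\nu$, then in the reduced grading
$$\dim_qe_\alpha Re_{\alpha'}=\sum_\lambda d_{\lambda\mu}(q)\,d_{\lambda\nu}(q).\tag{5}$$

### 5.2. Narrow partitions

Encode a partition by its set of *beads* $B(\lambda)=\{\lambda_j-j:j\ge1\}\subset\mathbb Z$. Adding a node of content $c$ moves a bead from site $c-1$ to site $c$. Among addable and removable nodes of a given residue, lower rows correspond to smaller contents.

Let $s(\lambda)$ be the side of the largest square in the diagram. It equals the number of beads on nonnegative sites, and also the number of empty negative sites. Write $\lambda'$ for the conjugate partition.

Suppose that $\lambda_1,\lambda_1'\le p$. Then all sites below $-p$ are occupied, and all sites from $p$ on are empty. Give position $r\in\{0,\dots,p-1\}$ the *upper site* $r$ and the *lower site* $r-p$. We identify $\lambda$ with the word determined by this table.

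| occupied sites | neither | both | lower only | upper only |
|---|---|---|---|---|
| letter | $\circ$ | $\times$ | $\wedge$ | $\vee$ |

The empty partition is $\wedge\cdots\wedge$. Let $w(\lambda)$ be the number of letters $\vee$, which is the number of hooks of length $p$.

Call $\lambda$ *narrow* if
$$\max(\lambda_1,\lambda_1')+s(\lambda)<p .$$
Every subdiagram of a narrow partition is narrow.

**Lemma 15.** *If $\mathbf i$ is the residue sequence of a standard tableau of narrow shape, then $x_{\mathbf i}=(q+q^{-1})^\ell y_C$ for some $\ell\ge0$ and some cup diagram $C$.*

*Proof.* We induct on the number of nodes. The empty partition is $y_C$ for the diagram consisting of $p$ rays.

Suppose that the claim holds for the tableau without its last node. Let $C$ be the resulting diagram and $\lambda$ the shape of this smaller tableau. Then $\lambda$ is narrow and is an orientation of $C$. Let $i$ be the last residue. Since $x_{\mathbf i}\ne0$, it suffices to show that $F_iy_C$ is $0$, $y_{C'}$ or $(q+q^{-1})y_{C'}$.

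*Case $1\le i\le p-1$.* Every orientation of $C$ fits in the $p\times p$ square, so only the contents $i$ and $i-p$ matter. Thus $F_i$ moves an upper or a lower bead from position $i-1$ to position $i$.

A lower move has exponent $0$. An upper move has exponent $1$ if the two lower sites are (occupied, empty), exponent $-1$ if they are (empty, occupied), and exponent $0$ otherwise. So, for $u\in\{\wedge,\vee\}$, the operator acts on these two positions by
$$(u,\circ)\mapsto(\circ,u),\qquad(\times,u)\mapsto(u,\times),\qquad(\times,\circ)\mapsto(\vee,\wedge)+q(\wedge,\vee).$$
It acts by (3) if both positions are free, and by zero in all remaining cases. The first two rules slide a free position, and the third creates an arc. Lemma 12 handles (3).

*Case $i=0$.* In $\lambda$, site $-p$ is occupied and site $p-1$ is empty. So position $0$ carries $\wedge$ or $\times$, and position $p-1$ carries $\wedge$ or $\circ$. We claim that neither position is the end of an arc of $C$. We use that the interval spanned by an arc holds equally many upper and lower beads in every orientation.

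Suppose that $(r,p-1)$ is an arc. Then $\lambda$ has $\vee$ at $r$, so $r<\lambda_1$. The interval holds at most $\lambda_1-r$ upper beads and at least $p-r-s(\lambda)$ lower beads. By narrowness, the second number exceeds the first, which is a contradiction.

Suppose that $(0,r)$ is an arc. Again $\lambda$ has $\vee$ at $r$. So site $r-p$ is empty, and $r-p\ge-\lambda_1'$. The interval therefore holds at least $p-\lambda_1'$ lower beads. It holds at most $s(\lambda)$ upper beads, which again contradicts narrowness.

Hence position $0$ is a ray or $\times$, and position $p-1$ is a ray or $\circ$. It follows that no orientation of $C$ has an addable or removable node of content $\pm p$. The only possible move takes a bead from site $-1$ to site $0$, and it has exponent $0$. This move is available exactly when both end positions are rays. It replaces them by $\times$ and $\circ$, which leaves a cup diagram. ∎

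**Proposition 16.** *If $D^\mu$ is a composition factor of $S^\lambda$ with $\lambda$ narrow, then $g_\mu=y_C$ for a cup diagram $C$ with $w(\lambda)$ arcs.*

*Proof.* Choose $\mathbf i$ with $e(\mathbf i)D^\mu\ne0$. Then $e(\mathbf i)S^\lambda\ne0$, so $\lambda$ has a standard tableau with residue sequence $\mathbf i$. Lemma 15 and (4) give
$$(q+q^{-1})^\ell y_C=\sum_\nu m_\nu\,g_\nu,\qquad m_\nu=m_\nu(\mathbf i).\tag{6}$$
Since $\lambda$ occurs here, $C$ has $w(\lambda)$ arcs.

Set $q=1$. The matrix $(d_{\rho\nu}(1))$, with both indices $p$-restricted, is unitriangular. Its inverse is integral, so (6) shows that every $m_\nu(1)$ is divisible by $2^\ell$.

Take any $\nu$ with $m_\nu\ne0$, and compare the coefficients of the partition $\nu$ in (6). At $q=1$, the left coefficient is at most $2^\ell$. On the right, all terms are nonnegative, and the term $m_\nu g_\nu$ already contributes $m_\nu(1)\ge2^\ell$. So no other term contributes. Thus $\nu$ is an orientation of $C$, and
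$$m_\nu=q^{\deg\nu}(q+q^{-1})^\ell .$$
Invariance under $q\mapsto q^{-1}$ forces $\deg\nu=0$.

Only one orientation has degree zero. The sum in (6) therefore has a single term, which must be $\nu=\mu$. Cancelling $(q+q^{-1})^\ell$ finishes the proof. ∎

### 5.3. Typical partitions

For large $n$, the prime number theorem provides a prime
$$3.8\sqrt n\le p\le3.9\sqrt n .$$
Put $a=5\cdot10^{-5}$. Call a partition $\lambda$ of $n$ *typical* if
$$\lambda_1,\lambda_1'\le2.75\sqrt n\qquad\text{and}\qquad w(\lambda)\ge a\sqrt n .$$
Since $s(\lambda)\le\sqrt n$, typical partitions are narrow. The *Plancherel measure* gives $\lambda$ the mass $(\dim S^\lambda)^2/n!$.

We use two results from probability.

**(P1)** [BOO00]. Choose a size from the Poisson distribution with mean $n$, and then a partition of that size from the Plancherel measure. Then $B(\lambda)$ is a determinantal process on $\mathbb Z$. Its kernel is the real orthogonal projection
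$$K(x,y)=\sum_{j\ge1}J_{x+j}(2\sqrt n)\,J_{y+j}(2\sqrt n),$$
where $J$ denotes the Bessel function. If $x/\sqrt n\to u\in(-2,2)$, then $K(x,x)\to\arccos(u/2)/\pi$.

**(P2)** [BBL09, PP14]. Consider a determinantal process on a finite set, with a Hermitian kernel whose spectrum lies in $[0,1]$. Let $N$ be its expected number of points. If $f$ changes by at most $1$ when one point is added or removed, then
$$\Pr\bigl[|f-\mathbb Ef|\ge t\bigr]\le5\exp\Bigl(-\frac{t^2}{16(t+2N)}\Bigr).$$

**Lemma 17.** *The partitions of $n$ that are not typical have Plancherel measure $e^{-\Omega(\sqrt n)}$.*

*Proof.* By the Robinson–Schensted correspondence, $\lambda_1$ is distributed as the length of the longest increasing subsequence of a random permutation. Hence
$$\Pr[\lambda_1\ge L]\le\binom nL\frac1{L!}\le\Bigl(\frac{e^2n}{L^2}\Bigr)^L .$$
For $L=\lceil2.75\sqrt n\rceil$ this is $e^{-\Omega(\sqrt n)}$, because $2.75>e$. The same bound holds for $\lambda_1'$.

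Let $W$ be the set of integers in $[1.92\sqrt n,\,1.98\sqrt n]$. Put
$$f(\lambda)=\#\{r\in W:\ r\in B(\lambda),\ r-p\notin B(\lambda)\}.$$
Then $f(\lambda)\le w(\lambda)$ whenever $\lambda_1,\lambda_1'\le p$.

We first bound $f$ in the Poisson model. The function $K(x,x)$ is nonincreasing in $x$. Every $r\in W$ satisfies $r\le1.98\sqrt n$ and $r-p\ge-1.98\sqrt n$. By (P1), uniformly for $r\in W$,
$$K(r,r)\ge\gamma-o(1),\qquad1-K(r-p,r-p)\ge\gamma-o(1),$$
where $\gamma=\arccos(0.99)/\pi>0.045$. The determinantal formula gives
$$\Pr[r\in B,\ r-p\notin B]=K(r,r)\bigl(1-K(r-p,r-p)\bigr)+K(r,r-p)^2\ge\gamma^2-o(1).$$
So $\mathbb Ef\ge(0.06\gamma^2-o(1))\sqrt n\ge2a\sqrt n$ for large $n$.

The function $f$ depends only on the $O(\sqrt n)$ sites in $W\cup(W-p)$, and each site affects one summand. Applying (P2) to the process on these sites gives $\Pr[f<a\sqrt n]\le e^{-\Omega(\sqrt n)}$.

Finally, the Poisson size equals $n$ with probability at least $1/(e\sqrt n)$. Conditioning on this event multiplies the bound by at most $e\sqrt n$. ∎

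### 5.4. The bound on matchings

*Proof of Theorem 1.* Let $n$ be large, and give $R=\mathbb F_p[S_n]$ the reduced grading. Call $\mu$ *good* if $D^\mu$ is a composition factor of $S^\lambda$ for some typical $\lambda$, and *bad* otherwise. We apply Proposition 10 to the idempotents $e_\alpha$ of good type. Let $e$ be their sum.

If $\alpha$ has good type $\mu$, then Proposition 16 gives $g_\mu=y_C$, where $C$ has at least $a\sqrt n$ arcs. Let $w_\alpha$ be its number of arcs. By (5) and Lemma 13, condition 2 holds with $w_0=\lceil a\sqrt n\rceil$.

For condition 1, evaluate (5) at $q=1$ and use $\dim S^\lambda=\sum_\nu d_{\lambda\nu}(1)\dim D^\nu$. This gives
$$\dim(1-e)R=\dim R(1-e)=\sum_\lambda\dim S^\lambda\sum_{\mu\text{ bad}}d_{\lambda\mu}(1)\dim D^\mu .$$
The inner sum vanishes for typical $\lambda$, and it is always at most $\dim S^\lambda$. By Lemma 17, condition 1 holds with $\eta=\exp(-\Omega(\sqrt n))$. Proposition 10 now gives, over $\mathbb F_p$,
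$$\widetilde M(S_n)\le\widetilde Q(t_{S_n})\le n!\,\exp(-\Omega(\sqrt n)).\tag{7}$$

A matching in $A_n^m$ is also a matching in $S_n^m$. So $\widetilde M(A_n)\le\widetilde M(S_n)$, and the index $2$ is absorbed in the exponential. Proposition 6 covers the finitely many remaining values of $n$, after decreasing $c$. Since $M(G^m)\le\widetilde M(G)^m$, the theorem follows. ∎

**Remark 18.** For our primes, the order $\sqrt n$ in the bound (7) on $\widetilde Q$ is sharp. Put $k=k(S_n)=e^{O(\sqrt n)}$. By Lemma 17, some typical $\lambda$ has $(\dim S^\lambda)^2\ge n!/(2k)$. By Proposition 16, $S^\lambda$ has no repeated composition factor. So it has one of dimension $d\ge(\dim S^\lambda)/k$. The algebra of $d\times d$ matrices is then a quotient of $R$, and $\widetilde Q(t_{S_n})\ge d^2\ge n!/(2k^3)$.

### 5.5. Progression-free sets

*Proof of Theorem 2.* Let $A\subseteq S_n$ contain no solution of $xz=y^2$ in pairwise distinct elements. We first pass to a subset on which squaring is injective.

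Let $\operatorname{cyc}(x)$ be the number of cycles of $x$. If $g$ has $m_j$ cycles of length $j$, then its centralizer has order $\prod_jj^{m_j}m_j!\le n^{\operatorname{cyc}(g)}$. Every square root of $x^2$ commutes with $x^2$, and $\operatorname{cyc}(x^2)\le2\operatorname{cyc}(x)$. So $x^2$ has at most $n^{2\operatorname{cyc}(x)}$ square roots.

Take $c$ from Theorem 1. Put $h=c\sqrt n/(4\ln n)$ and $u=\lceil n^{1/4}\rceil$. For uniformly random $x\in S_n$,
$$\mathbb E\,u^{\operatorname{cyc}(x)}=\binom{n+u-1}{u-1}\le(n+1)^u=e^{o(\sqrt n)},\qquad u^h\ge e^{c\sqrt n/16}.$$
By Markov's inequality, for large $n$ at most $n!\,e^{-c\sqrt n/17}$ permutations have more than $h$ cycles. Remove these from $A$, and keep one element for each remaining square. The resulting set $A'$ satisfies
$$|A|\le e^{c\sqrt n/2}|A'|+n!\,e^{-c\sqrt n/17}.$$

In $A'$, the equation $xz=y^2$ forces $x=y=z$. Indeed, two of the three elements must agree. If $y$ is one of them, we cancel it. If $x=z$, we use that squaring is injective on $A'$.

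Hence the triples $(x,x,x^{-2})$, for $x\in A'$, form a multiplicative matching. Theorem 1 gives $|A'|\le n!\,e^{-c\sqrt n}$. We may therefore take $c'=c/18$. ∎

### 5.6. The barrier for symmetric and alternating groups

*Proof of Theorem 3.* The classical bound on the number of partitions is $k(S_n)\le e^{\pi\sqrt{2n/3}}$. Also $k(A_n)\le2k(S_n)$. So $\ln k(G)\le4\sqrt n$ for both groups, and Theorem 1 gives $\iota(G)\ge1+c/4$. Relative irreversibility is unchanged by taking powers. Theorem 8 gives the claim with $\varepsilon=c/2$. ∎

## 6. Outlook for further bounds

We have not optimized the constants, and those given by the proof are very small. In particular, Theorem 3 does not exclude that symmetric groups could improve on the recent bound $\omega\le9/4$ [OAI26].

The Young subgroups of [CU03], combined with the construction behind Proposition 4, give matchings of size $n!\,e^{-O(n)}$. The true saving thus lies between $e^{\Omega(\sqrt n)}$ and $e^{O(n)}$. By Remark 18, a subrank bound of larger order would have to use different primes.

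Our prime depends on $n$. For this reason, the proof gives no uniform barrier for products of symmetric groups of widely different degrees. A version of (7) in one fixed characteristic, proved through the support functional, would cover these products too.
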